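\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{times}
\usepackage[T1]{fontenc}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cU}{{\cal U}}

\begin{document}
\title{Subsampled inscribed ellipsoid methods for convex programs with many constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study convex programs in $d$ variables whose $N$ constraints are too many to be stored and are inspected in rounds, for instance in passes over a stream. For general convex constraints, Clarkson's sampling method and cutting plane methods need a number of rounds that is linear in $d$. We show that linear growth can be avoided while collecting only a nearly linear number of constraints. The proposed method follows a path of penalized inscribed ellipsoids and solves each subproblem inexactly, on a subsample selected by random thresholds. For arbitrary convex constraints it reaches accuracy $\epsilon$ in $O(\sqrt d\,\log N\log(d/\epsilon))$ rounds. In expectation, each subsample has $O(d\log N)$ members and the whole run collects $O(d\log^2N\log(d/\epsilon))$ distinct constraints. A trade-off between rounds and sample size is derived as well. The bounds involve no smoothness constant, barrier parameter, number of facets or VC dimension of the constraints. Streaming and distributed versions of the method are also given.
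\end{abstract}

\section{Introduction}
Our subject is the convex program
\be\label{problem}
\min_{x\in\R^d} f(x)\quad\mbox{subject to}\quad g_i(x)\le 0,\quad i=1,\ldots,N,
\ee
where $f$ and all $g_i$ are convex and $N$ is much larger than $d$. Linear and second order cone programs, hard margin classification, smallest enclosing balls and scenario approximations of robust programs all have this form. In such problems the constraints often reside in external memory or on many machines. The algorithm can then work only in \emph{rounds}: it announces a test, the test is applied to every constraint, and the constraints that pass are handed over. Two costs matter, the number of rounds and the number of constraints collected.

About $d$ constraints determine the solution, and there are two classical ways of finding a good subfamily. Clarkson's method \cite{clarkson} solves a sampled problem and looks for the constraints violated by its solution. It needs $O(d)$ rounds with subproblems of size $O(d\sqrt N)$, or $O(d\log N)$ rounds with subproblems of size $O(d^2)$. Cutting plane methods \cite{tke,vaidya} collect one constraint per round and reach accuracy $\epsilon$ in $O(d\log(d/\epsilon))$ rounds. In both cases the number of rounds is linear in the dimension. For linear constraints, an interior point method lowers it to roughly $\sqrt d$ \cite{liu}. That method depends on a barrier designed for polytopes, and it aggregates all the constraints into dense matrices instead of selecting a few of them.

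These results leave the following question open. Can every convex program be solved to high accuracy in a number of rounds that is sublinear in $d$, while collecting a number of constraints that is nearly linear in $d$?

We give an affirmative answer. Put $L=\log(d/\epsilon)$ and let $r\ge1$ be any integer. Our method always returns an $\epsilon$-solution of (\ref{problem}) after
$$O(r\sqrt d\,L)$$
rounds. The expected number of constraints selected in any one round is $O(rN^{1/r}d)$, and the expected number of distinct constraints selected in the whole run is $O(r^2N^{1/r}dL)$. For $r=2$ the subproblems have the same size as in Clarkson's first method, but there are $O(\sqrt d\,L)$ rounds in place of $O(d)$. For $r=\lceil\log_2N\rceil$ we collect as many constraints as a cutting plane method, up to logarithmic factors, and save a factor of about $\sqrt d$ in the rounds.

The method keeps an ellipsoid inside the feasible set. Each constraint has a score, which measures how close it is to the ellipsoid, and a random threshold. A penalty is paid when the score exceeds the threshold. As the weight of the objective grows, the ellipsoids that best balance objective, volume and penalty trace a path. Our main tool is a growth inequality for these ellipsoids, with absolute constants, valid for arbitrary convex sets. It has three consequences. First, all scores change little when the weight grows by a factor $1+O(1/(r\sqrt d))$, so one round finds every constraint that matters at the next step. Second, a coarse solution of each subproblem is sufficient. Third, a constraint that comes near its threshold would have carried a substantial multiplier had its threshold been one level lower. The last fact bounds the sample size, even though the path depends on all the random choices.

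Three limitations should be stated. We compute $\epsilon$-solutions, whereas Clarkson's method is exact. We do not prove a matching lower bound on the number of rounds. Finally, the main theorems count rounds and constraints. The arithmetic cost is polynomial when one can test efficiently whether an ellipsoid satisfies a constraint, as for linear and second order cone constraints, but we do not claim this for all convex sets.

Section 2 presents the method, the growth inequality and the bound on the number of rounds, all of which hold for any choice of the thresholds. In Section 3 the thresholds are drawn at random, the sample sizes are estimated and the result for (\ref{problem}) is stated as Theorem \ref{main}. Section 4 treats implementation. Two technical proofs are placed in the Appendix.

\subsection{Related work}

The closest results are those on sampling for LP-type problems. Following Clarkson \cite{clarkson} and Chan and Chen \cite{chan}, Assadi, Karpov and Zhang \cite{akz} solve a problem of combinatorial dimension $\nu$ and VC dimension $\lambda$ exactly in $O(\nu r)$ passes, storing $\widetilde O(\lambda\nu N^{1/r}+\nu^2)$ constraints. Here $\widetilde O$ hides logarithmic factors, and both $\nu$ and $\lambda$ are of order $d$ already for linear programs. \c{C}ekirge, Gay and Woodruff \cite{cgw} consider $\epsilon$-solutions of geometric LP-type problems and remove the dependence on $N$, using $O(d^2\log(1/\epsilon))$ passes with polynomial space. We keep a logarithmic dependence on $N$, reduce the dependence of the rounds on $d$ to $\sqrt d$, and need no bound on the VC dimension.

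Square root pass bounds are known for particular classes of problems. Liu, Song, Zhang, Zhang and Zhou \cite{liu} solve linear programs in $\widetilde O(\sqrt d\log(1/\epsilon))$ passes and $\widetilde O(d^2)$ space. Van den Brand, Song and Weng \cite{bsw} compute minimum cost flows on $d$ vertices in $\widetilde O(\sqrt d)$ passes and $\widetilde O(d^{1.5})$ space. For general Lipschitz convex functions, the parallel method of \cite{bjlls} takes $\widetilde O(d^{1/3}\epsilon^{-2/3})$ rounds, which is polynomial in $1/\epsilon$. The universal barrier \cite{nn} gives a path of $O(\sqrt d\,L)$ steps in any convex body, but it is defined through the whole feasible set and provides no rule for selecting constraints.

Several ingredients have a history. Inscribed ellipsoids entered convex optimization with Tarasov, Khachiyan and Erlikh \cite{tke}. Lee and Sidford \cite{ls} showed that the log-volume of an approximate John ellipsoid is a nearly optimal barrier for a polytope. Our optimality conditions are of the type found by John \cite{john}, and Lemma \ref{growth} is a quantitative relative of Ball's proof that such conditions are sufficient \cite{ball}. Working sets of nearly active constraints are standard in constraint-reduced interior point methods \cite{taw}. The device of shifting a geometrically distributed variable by one level is familiar from the analysis of the perturbed leader \cite{kv}, and it plays here the role that the sampling lemma \cite{gw} plays for Clarkson's method.

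\section{Subsampled inscribed ellipsoid method}

We begin with notation and a normal form of the problem. The symbol $\|\cdot\|$ stands for the Euclidean norm of a vector and the spectral norm of a matrix, $\Ball$ is the closed unit ball, $y_+=\max\{y,0\}$ and $\cN=\{1,\ldots,N\}$ with $N\ge2$. We always take $\epsilon\in(0,1/2]$ and $L=\log(d/\epsilon)$. Until Subsection 3.1 we work with
\be\label{normal}
\min\ c^Tx\quad\mbox{subject to}\quad x\in K=K_0\cap K_1\cap\cdots\cap K_N .
\ee

\noindent
{\bf Assumption A1} We have $\|c\|=1$ and $K_0=2\Ball$. For $i\in\cN$ the set $K_i$ is closed and convex, and $\Ball\subseteq K_i\ne\R^d$.
\vskip 5pt

Subsection 3.1 reduces (\ref{problem}) to this form without requiring a feasible starting point. Under A1 the polar $K_i^\circ=\{a: a^Ty\le1 \mbox{ for all } y\in K_i\}$ is a compact subset of $\Ball$ different from $\{0\}$. Moreover, $K_i=\{y:a^Ty\le1\mbox{ for all }a\in K_i^\circ\}$, and $y$ is interior to $K_i$ exactly when all these inequalities are strict.

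An ellipsoid $x+B\Ball$ is identified with the pair $E=(x,B)$, where $B$ is symmetric positive definite. The \emph{score} of constraint $i\in\{0\}\cup\cN$ is
\be\label{score}
\sigma_i(E)=\max_{a\in K_i^\circ}\frac{\|Ba\|}{1-a^Tx}>0
\ee
if $x$ is interior to $K_i$, and $\sigma_i(E)=+\infty$ otherwise. Thus $\sigma_i(E)\le\sigma$ means that $x+\sigma^{-1}B\Ball\subseteq K_i$.

Let thresholds $\theta_i\in[1/2,3/4]$, $i\in\cN$, be given. Define the convex penalties
$$
\psi_0(\sigma)=\begin{cases}0,&\sigma\le1/4,\\ +\infty,&\sigma>1/4,\end{cases}
\qquad
\psi_i(\sigma)=\begin{cases}\frac12(\sigma-\theta_i)_+^2,&\sigma\le1,\\ +\infty,&\sigma>1,\end{cases}
$$
and, for $t\ge0$ and $\cS\subseteq\cN$,
\be\label{phi}
H_t(E)=t\,c^Tx-\log\det B,\qquad
\Phi_{t,\cS}(E)=H_t(E)+\sum_{i\in\{0\}\cup\cS}\psi_i(\sigma_i(E)).
\ee
We call $\Phi_{t,\cN}$ the full function and $\Phi_{t,\cS}$ a subsampled function. The \emph{excess} of constraint $i\in\cN$ is $e_i=(\sigma_i-\theta_i)_+$, and we put $e_0=0$. The optimality conditions for the full function are derived in the Appendix.

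\begin{lem}\label{kkt}
Let A1 hold and $t\ge 0$. Then $\Phi_{t,\cN}$ has a minimizer. If $E=(x,B)$ is a minimizer, with scores $\sigma_i$, then there are finitely many indices $i_j\in\{0\}\cup\cN$, vectors $a_j\in K_{i_j}^\circ$ attaining the maximum in (\ref{score}), and numbers $\lambda_j>0$ with the following properties. For $u_j=Ba_j/\|Ba_j\|$ and $s_j=\sigma_{i_j}$,
\be\label{john}
\sum_j\lambda_ju_ju_j^T=I,\qquad tBc+\sum_j\lambda_js_ju_j=0 .
\ee
The multipliers $w_i=\sigma_i^{-1}\sum_{j:\,i_j=i}\lambda_j$ satisfy $w_i\in\partial\psi_i(\sigma_i)$ for all $i\in\{0\}\cup\cN$.
\end{lem}

The last condition says that $w_i=e_i+\pi_i$, where $\pi_i\ge0$ vanishes unless the score is at its cap, which is $1/4$ for $i=0$ and $1$ otherwise. Hence $s_j\in[1/4,1]$ for all $j$, and $w_i=0$ whenever $i\in\cN$ and $\sigma_i<\theta_i$.

Let us collect some consequences. The trace of (\ref{john}) gives $\sum_j\lambda_j=d$. Since $e_i\le 1/2$, and $\sigma_i\ge1/2$ when $e_i>0$,
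\be\label{mass}
\sum_ie_i\le2\sum_iw_i\sigma_i=2d,\qquad \|e\|\le\sqrt d .
\ee
The cap on $\sigma_0$ gives the first of the bounds
\be\label{Bc}
\|B\|\le1/2,\qquad t\|Bc\|\le\sqrt d .
\ee
The second holds because $|\sum_j\lambda_js_ju_j^Tv|^2\le(\sum_j\lambda_j)(\sum_j\lambda_j(u_j^Tv)^2)=d$ for every unit vector $v$. Finally, $s_ju_j=Ba_j/(1-a_j^Tx)$, so every $y\in K$ satisfies
\be\label{gap}
t\,c^T(x-y)=\sum_j\lambda_j\frac{a_j^T(y-x)}{1-a_j^Tx}\le\sum_j\lambda_j=d .
\ee

Now let $E$ and $w$ be as in Lemma \ref{kkt}. Let $E'=(x',B')$ be any ellipsoid whose scores $\sigma_i'$ are finite whenever $w_i>0$. We measure its distance from $E$ by
$$
h=B^{-1}(x'-x),\qquad C=\big(B^{-1}(B')^2B^{-1}\big)^{1/2},
$$
and we introduce the increase of the Lagrangian,
\be\label{G}
G=H_t(E')-H_t(E)+\sum_{i:\,w_i>0}w_i(\sigma_i'-\sigma_i).
\ee
The whole analysis rests on the next Lemma. Its last part covers all constraints, including those with zero multiplier.

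\begin{lem}\label{growth}
Under A1 the following statements hold.
\begin{itemize}
\item[a)] $G\ge\dfrac{\|h\|^2}{32(1+\|h\|)}$. In particular $G\ge0$.
\item[b)] If $G\le1/400$, then $\|h\|\le7\sqrt G$ and $\|C-I\|\le3\sqrt G$.
\item[c)] For $i\in\cN$ we have $|\sigma_i'-\sigma_i|\le20\sqrt G$, provided that $G\le1/400$ or $\sigma_i'\le1$.
\end{itemize}
\end{lem}

{\em Proof.} We have $\|B'a\|=\|CBa\|$ for all $a$, and $\det C=\det B'/\det B$. For $a\neq0$ with $a^Tx<1$, put $u=Ba/\|Ba\|$ and $s=\|Ba\|/(1-a^Tx)$. Then
\be\label{ratio}
\|B'a\|=\|Ba\|\,\|Cu\|,\qquad 1-a^Tx'=(1-a^Tx)(1-s\,u^Th).
\ee
Define
$$
p_j=\|Cu_j\|,\qquad y_j=1-s_ju_j^Th,\qquad q_j=p_j/y_j,\qquad \gamma_j=\log p_j-u_j^T(\log C)u_j .
$$
As $\sigma'_{i_j}$ is finite, (\ref{ratio}) shows that $y_j>0$ and
\be\label{qbound}
q_j\le\sigma'_{i_j}/\sigma_{i_j}.
\ee
Also $\gamma_j\ge0$, by $p_j\ge u_j^TCu_j$ and Jensen's inequality. We use the function
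\be\label{varphi}
\varphi(y)=y-1-\log y=\int_1^y\frac{\tau-1}{\tau}\,d\tau\ \ge\ \frac{(y-1)^2}{2\max\{1,y\}},\qquad y>0 .
\ee
Conditions (\ref{john}) give $t\,c^T(x'-x)=\sum_j\lambda_j(y_j-1)$ and $\log\det C=\sum_j\lambda_ju_j^T(\log C)u_j$. Therefore
\be\label{identity}
H_t(E')-H_t(E)=\sum_j\lambda_j\big(\varphi(y_j)+\gamma_j-\log q_j\big).
\ee
By (\ref{qbound}) and the definition of $w_i$, the sum in (\ref{G}) is at least $\sum_j\lambda_j(q_j-1)$. Adding this to (\ref{identity}) we get
\be\label{key}
G\ \ge\ \sum_j\lambda_j\big(\varphi(y_j)+\varphi(q_j)+\gamma_j\big),
\ee
and every term on the right is nonnegative.

a) We have $y_j\le1+\|h\|$ and $\sum_j\lambda_j(y_j-1)^2=\sum_j\lambda_js_j^2(u_j^Th)^2\ge\|h\|^2/16$. The claim follows from (\ref{varphi}) and (\ref{key}).

b) If $G\le1/400$, part a) forces $\|h\|<1/2$ and then $\|h\|^2\le48G$. In particular $y_j\in[1/2,3/2]$. For $y$ in this interval and $q>0$ we claim that
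$$
(q-1)(y-1)\le2\varphi(q)+2\varphi(y).
$$
If $q\le2$, the left side is at most $\frac12(q-1)^2+\frac12(y-1)^2$ and (\ref{varphi}) applies. If $q>2$, it is at most $(q-1)/2\le(q-1)^2/q\le2\varphi(q)$. Since $\varphi(qy)=\varphi(q)+\varphi(y)+(q-1)(y-1)$, we obtain $\varphi(p_j)\le3\varphi(q_j)+3\varphi(y_j)$. Furthermore,
$$
\varphi(p_j)+\gamma_j=p_j-1-u_j^T(\log C)u_j\ \ge\ u_j^T\varphi(C)u_j .
$$
Summing with weights $\lambda_j$ and using (\ref{john}) and (\ref{key}), we find ${\rm tr}\,\varphi(C)\le3G$. Thus each eigenvalue $\mu$ of $C$ has $\varphi(\mu)\le3G$. By (\ref{varphi}) this gives first $\mu\le3/2$ and then $(\mu-1)^2\le9G$.

c) Suppose that $G\le1/400$ and take $a\in K_i^\circ$, $a\ne0$. Its ratio $s$ is at most $\sigma_i\le1$. By (\ref{ratio}) and b) we have $a^Tx'<1$ and
$$
\left|\frac{\|B'a\|}{1-a^Tx'}-s\right|
=s\,\frac{\big|\,\|Cu\|-1+s\,u^Th\,\big|}{1-s\,u^Th}\le2\,(3+7)\sqrt G .
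$$
Maximizing over $a$ proves the claim. If $G>1/400$ and $\sigma_i'\le1$, the claim holds because both scores lie in $(0,1]$ and $20\sqrt G>1$. $\Box$
\vskip 5pt

A first consequence is that the full function can be replaced by a subsampled one, which need not be minimized accurately.

\begin{lem}\label{inexact}
Under A1 the minimizer $E=(x,B)$ of $\Phi_{t,\cN}$ is unique. Suppose that $\cS\supseteq\{i\in\cN:\sigma_i(E)\ge\theta_i\}$ and that
$\Phi_{t,\cS}(E')\le\inf\Phi_{t,\cS}+(\eta/20)^2$ for some $\eta\in(0,1]$. Then
$$
\|B^{-1}(x'-x)\|\le1\quad\mbox{and}\quad|\sigma_i(E')-\sigma_i(E)|\le\eta\quad\mbox{for all }i\in\cN .
$$
\end{lem}

{\em Proof.} Let $E$ be any minimizer. Its multipliers vanish outside $\{0\}\cup\cS$ and are subgradients of the penalties. Hence $\Phi_{t,\cS}(E')-\Phi_{t,\cS}(E)\ge G$ whenever the left side is finite. If $\cS=\cN$ and $E'$ is another minimizer, then $G=0$ and Lemma \ref{growth} b) gives $E'=E$. For $E'$ as in the statement we get $G\le(\eta/20)^2$, and parts b) and c) apply. $\Box$

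\subsection{Round complexity}

Fix an integer $r\ge1$ and set
\be\label{param}
\eta=\frac1{16r},\qquad \alpha=\frac{\eta}{320\sqrt d},\qquad t_k=\sqrt d\,\big((1+\alpha)^k-1\big).
\ee
Let $T$ be the first index with $t_T\ge2d/\epsilon$, so that
\be\label{T}
T=\left\lceil\frac{\log(1+2\sqrt d/\epsilon)}{\log(1+\alpha)}\right\rceil=O(r\sqrt d\,L).
\ee
The Subsampled Inscribed Ellipsoid (SIE) method starts from $\widetilde E_0=(0,I/2)$, performs iterations $k=0,\ldots,T-1$ of Algorithm 2.1 and returns the center $\widetilde x_T$ of $\widetilde E_T$. Only Step 1 accesses the full list of constraints, so an iteration costs one round.

\begin{center}
\framebox[\textwidth]{\parbox{0.95\textwidth}{\vspace{4pt}
{\bf Algorithm 2.1: $k$-th iteration of Algorithm SIE}\\[4pt]
Given $\widetilde E_k$, thresholds $\theta_i\in[1/2,3/4]$ and the parameters (\ref{param}).
\begin{description}
\item[Step 1.] Collect the subsample $\cS_k=\{i\in\cN:\ \sigma_i(\widetilde E_k)\ge\theta_i-2\eta\}$.
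\item[Step 2.] Find $\widetilde E_{k+1}$ such that
$$\Phi_{t_{k+1},\cS_k}(\widetilde E_{k+1})\le\inf\Phi_{t_{k+1},\cS_k}+(\eta/20)^2 .$$
\end{description}}}
\end{center}

Denote by $E_k=(x_k,B_k)$ the minimizer of the full function $\Phi_{t_k,\cN}$ and by $e^k$ its vector of excesses. These objects depend on the thresholds but not on how Step 2 is carried out. The ellipsoid $(0,I/2)$ has the largest volume allowed by $\sigma_0\le1/4$, and its other scores are at most $1/2$. Hence $E_0=\widetilde E_0$ and $e^0=0$.

We shall twice compare minimizers of two full functions. Let $E$ correspond to the weight $t$ and $E'$ to the weight $t'$, possibly with different thresholds, and let $w,w'$ be their multipliers. Add to (\ref{G}) the same quantity with the roles of the two minimizers exchanged, which is nonnegative by Lemma \ref{growth} a). The determinants cancel, and
\be\label{compare}
G+\sum_{i=0}^N(w_i'-w_i)(\sigma_i'-\sigma_i)\ \le\ (t-t')\,c^T(x'-x).
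\ee
If $\psi_i$ is the same in both functions, then
\be\label{monotone}
(w_i'-w_i)(\sigma_i'-\sigma_i)\ \ge\ (e_i'-e_i)^2 .
\ee
Indeed, $(\pi_i'-\pi_i)(\sigma_i'-\sigma_i)\ge0$, and the excess is a nondecreasing $1$-Lipschitz function of the score.

\begin{lem}\label{step}
Under A1, for all $k\ge 0$ and $i\in\cN$,
$$
|\sigma_i(E_{k+1})-\sigma_i(E_k)|\le\eta\qquad\mbox{and}\qquad\|e^{k+1}-e^k\|\le\eta/20 .
$$
\end{lem}

{\em Proof.} Put $\beta=\eta/160$. By (\ref{Bc}) and (\ref{param}),
$$(t_{k+1}-t_k)\|B_kc\|=\alpha(\sqrt d+t_k)\|B_kc\|\le2\alpha\sqrt d=\beta .$$
For $E=E_k$ and $E'=E_{k+1}$, inequalities (\ref{compare}) and (\ref{monotone}) therefore yield
$$
G+\|e^{k+1}-e^k\|^2\le\beta\|h\| .
$$
With Lemma \ref{growth} a) this gives $\|h\|\le32\beta(1+\|h\|)$, and so $\|h\|\le64\beta$ because $\beta\le1/64$. Consequently $\sqrt G$ and $\|e^{k+1}-e^k\|$ are both at most $8\beta=\eta/20$. The bound on the scores follows from Lemma \ref{growth} c). $\Box$

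\begin{teo}\label{rounds}
Let A1 hold. For every choice of thresholds in $[1/2,3/4]$, Algorithm SIE generates ellipsoids with
\be\label{track}
|\sigma_i(\widetilde E_k)-\sigma_i(E_k)|\le\eta,\qquad i\in\cN,\quad k=0,\ldots,T .
\ee
After $T=O(r\sqrt d\,L)$ rounds it returns $\widetilde x_T\in K$ with $c^T\widetilde x_T\le\min_{y\in K}c^Ty+\epsilon$.
\end{teo}

{\em Proof.} Inequality (\ref{track}) is true for $k=0$. Assume it for some $k<T$ and let $i\notin\cS_k$. By Lemma \ref{step},
$$
\sigma_i(E_{k+1})\le\sigma_i(E_k)+\eta\le\sigma_i(\widetilde E_k)+2\eta<\theta_i .
$$
Thus Lemma \ref{inexact} applies with $t=t_{k+1}$ and $\cS=\cS_k$, and gives (\ref{track}) for $k+1$.

All scores of $\widetilde E_T$ are finite, by (\ref{track}) and the cap on $\sigma_0$, so $\widetilde x_T\in K$. Lemma \ref{inexact} and (\ref{Bc}) give $c^T(\widetilde x_T-x_T)\le\|B_Tc\|\le\sqrt d/t_T$. Together with (\ref{gap}) this shows $c^T(\widetilde x_T-y)\le2d/t_T\le\epsilon$ for all $y\in K$. $\Box$

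\section{Expected sample size}

So far the thresholds were arbitrary and the subsamples may be large. For example, if many copies of one constraint share a threshold, then they are all selected together. We now draw the thresholds at random, once, before the first round.

\vskip 5pt\noindent
{\bf Assumption A2} Let $\rho=N^{1/r}$. The thresholds are $\theta_i=3/4-4\eta J_i$, where the levels $J_i\in\{0,\ldots,r\}$, $i\in\cN$, are independent and $P(J_i\ge j)=\rho^{-j}$ for $j=0,\ldots,r$.
\vskip 5pt

By (\ref{param}) these thresholds lie in $[1/2,3/4]$. We use two properties of the distribution,
\be\label{shift}
P(J_i=r)=1/N,\qquad P(J_i=j)\le\rho\,P(J_i=j+1),\quad j=0,\ldots,r-1 .
\ee

The estimate (\ref{mass}) limits the number of constraints that exceed their thresholds by a definite amount. Step 1, however, also selects constraints slightly below their thresholds, and the scores depend on all the levels. The following Lemma connects the two kinds of constraints.

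\begin{lem}\label{lower}
Let A1 hold and let $E$ minimize the full function at weight $t$. Suppose that $\sigma_i(E)\ge\theta_i-3\eta$ and $\theta_i-4\eta\ge1/2$ for some $i\in\cN$. Replace $\theta_i$ by $\theta_i'=\theta_i-4\eta$, keep the other thresholds, and let $E'$ be the new minimizer at weight $t$. Then
$$e_i'=(\sigma_i(E')-\theta_i')_+\ge\eta/401 .$$
\end{lem}

{\em Proof.} If $\sigma_i'\ge\sigma_i$, then $e_i'\ge\eta$. Otherwise $\sigma_i'<\sigma_i\le1$, so the cap is inactive at $E'$ and $w_i'=e_i'$. We use (\ref{compare}) with $t'=t$ and drop the indices other than $i$ by means of (\ref{monotone}). This leaves
$$
G\le(w_i'-w_i)(\sigma_i-\sigma_i')\le e_i'\,(\sigma_i-\sigma_i').
$$
Lemma \ref{growth} c) gives $(\sigma_i-\sigma_i')^2\le400\,G$, hence $\sigma_i-\sigma_i'\le400\,e_i'$. Therefore
$$
e_i'\ge\sigma_i'-\theta_i'=(\sigma_i-\theta_i')-(\sigma_i-\sigma_i')\ge\eta-400\,e_i',
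$$
as required. $\Box$

\begin{teo}\label{size}
Let A1 and A2 hold, and let $\cU=\cS_0\cup\cdots\cup\cS_{T-1}$ be the set of all constraints collected by Algorithm SIE. Then
\begin{itemize}
\item[a)] $\Ex|\cS_k|=O(rN^{1/r}d)$ for each $k=0,\ldots,T-1$;
\item[b)] $\Ex|\cU|=O(r^2N^{1/r}dL)$.
\end{itemize}
The implied constants are absolute.
\end{teo}

{\em Proof.} Fix a set ${\cal I}\subseteq\{0,\ldots,T-1\}$ of iterations and consider the events
\begin{eqnarray*}
A_i&=&\{\sigma_i(E_k)\ge\theta_i-3\eta\ \mbox{ for some }k\in{\cal I}\},\\
D_i&=&\{e_i^k\ge\eta/401\ \mbox{ for some }k\in{\cal I}\}.
\end{eqnarray*}
The weights $t_k$ are deterministic, so both events are determined by the levels. By (\ref{track}), constraint $i$ can be selected at an iteration in ${\cal I}$ only if $A_i$ occurs.

Condition on all levels other than $J_i$. If $A_i$ occurs for $J_i=j<r$, then Lemma \ref{lower} shows that $D_i$ occurs for $J_i=j+1$. Summing over $j$ and using (\ref{shift}), we obtain $P(A_i)\le1/N+\rho P(D_i)$. Consequently
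\be\label{count}
\Ex\Big|\bigcup_{k\in{\cal I}}\cS_k\Big|\ \le\ 1+\rho\;\Ex\,\big|\{i:D_i\mbox{ occurs}\}\big| .
\ee
We bound the last cardinality for every realization of the levels.

a) Take ${\cal I}=\{k\}$. By (\ref{mass}), at most $802\,d/\eta=O(rd)$ excesses reach $\eta/401$.

b) Take ${\cal I}=\{0,\ldots,T-1\}$. Recall that $e^0=0$. The Cauchy-Schwarz inequality, Lemma \ref{step} and (\ref{mass}) give
\begin{eqnarray*}
\sum_i\max_{k\le T}\,(e_i^k)^2&\le&\sum_{k=0}^{T-1}\sum_i\big|(e_i^{k+1})^2-(e_i^k)^2\big|\\
&\le&\sum_{k=0}^{T-1}\|e^{k+1}-e^k\|\,\|e^{k+1}+e^k\|\ \le\ \frac{T\eta\sqrt d}{10}.
\end{eqnarray*}
Each event $D_i$ that occurs contributes at least $(\eta/401)^2$ to the left side. So at most $401^2\,T\sqrt d/(10\eta)$ of them occur, and this is $O(r^2dL)$ by (\ref{T}). In both cases (\ref{count}) completes the proof. $\Box$

\subsection{General convex programs}

We return to problem (\ref{problem}), under the following normalization.

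\vskip 5pt\noindent
{\bf Assumption B1} The functions $f,g_1,\ldots,g_N:\R^d\to\R$ are convex and $1$-Lipschitz, and (\ref{problem}) has a solution $x^*$ with $\|x^*\|\le1$.
\vskip 5pt

Other Lipschitz constants and other bounds on $\|x^*\|$ are removed by scaling and appear only inside the logarithm $L$. A constraint $x\in X_i$ with an arbitrary closed convex set $X_i$ is covered by $g_i={\rm dist}(\cdot,X_i)$. The feasible set may have empty interior.

\begin{teo}\label{main}
Let B1 hold, let $r\ge1$ be an integer and $\epsilon\in(0,1/2]$. There is a randomized method that makes $O(r\sqrt d\,L)$ rounds and always returns a point $x$ with
$$
f(x)\le f(x^*)+\epsilon,\qquad g_i(x)\le\epsilon,\quad i=1,\ldots,N .
$$
In expectation it selects $O(rN^{1/r}d)$ constraints in each round and $O(r^2N^{1/r}dL)$ distinct constraints in total. For $r=\lceil\log_2N\rceil$ the three bounds are
$$
O(\sqrt d\,L\log N),\qquad O(d\log N),\qquad O(dL\log^2N).
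$$
\end{teo}

{\em Proof.} Put $F_i(x)=\frac\epsilon4\,(f(x)-f(0))+g_i(x)_+$ and
$$
K_i=\{(x,v)\in\R^{d+1}:\ F_i(x)\le6+4v\},\qquad i\in\cN .
$$
Each $K_i$ is a closed convex proper subset of $\R^{d+1}$, determined by $f$ and the single constraint $g_i$. The function $F_i$ is $2$-Lipschitz, and $F_i(0)\le1$ because $g_i(x^*)\le0$. On the unit ball we thus have $F_i(x)-4v\le1+\sqrt{20}<6$. Hence A1 holds in dimension $d+1$ for the objective $v$.

Let $v^*=\frac14\big(\frac\epsilon4(f(x^*)-f(0))-6\big)$. The point $(x^*,v^*)$ belongs to every $K_i$, $i\in\cN$. It also belongs to $K_0$, since $|v^*|\le25/16$. We run Algorithm SIE with thresholds as in A2 and accuracy $\epsilon^2/16$. By Theorem \ref{rounds} it returns $(x,v)\in K$ with $v\le v^*+\epsilon^2/16$. This implies
$$
\frac\epsilon4\,(f(x)-f(x^*))+g_i(x)_+\le\frac{\epsilon^2}4,\qquad i\in\cN .
$$
It follows that $f(x)-f(x^*)\le\epsilon$. Moreover, $f(x^*)-f(x)\le\|x^*-x\|\le3$, so $g_i(x)\le\epsilon^2/4+3\epsilon/4\le\epsilon$. The counts come from Theorems \ref{rounds} and \ref{size}, as $\log(16(d+1)/\epsilon^2)=O(L)$. $\Box$
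\vskip 5pt

A subfamily that determines the optimal value must in general have $d$ members, as the problem of minimizing $\sum_ix_i$ subject to $x_i\ge0$ shows. In this sense the sample size is optimal up to logarithmic factors. If at most $m$ new constraints can be transferred at a time, each round can be split into several, for a total of at most $T+|\cU|/m$. The expected total is $\widetilde O((\sqrt d+d/m)L)$. Up to logarithmic factors, this is a linear speedup over cutting plane methods for all $m\le\sqrt d$.

\section{Implementation}

In this section $r=\lceil\log_2N\rceil$, the objective is known in advance, and Step 2 is carried out by a fixed deterministic rule.

\subsection{Streams and distributed data}

Machines holding parts of the data can keep the thresholds of their own constraints. A streaming algorithm cannot store $N$ thresholds, but it turns out that it does not have to.

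\begin{cor}\label{stream}
Under B1, a point as in Theorem \ref{main} can be computed in each of the following ways.
\begin{itemize}
\item[a)] Let the constraints be spread over any number of machines that share a broadcast channel. Then $O(\sqrt d\,L\log N)$ rounds suffice, and the expected number of constraints broadcast, each with its index and level, is $O(dL\log^2N)$.
\item[b)] Let the constraints arrive in a stream. Then $O(\sqrt d\,L\log N)$ passes suffice. Apart from counters, the state carried from one stream item to the next is a growing list of constraints with their indices and levels, whose expected final length is $O(dL\log^2N)$.
\end{itemize}
\end{cor}

{\em Proof.} The list of constraints selected in rounds $0,\ldots,k-1$, with their levels, determines successively $\cS_0,\widetilde E_1,\cS_1,\ldots,\widetilde E_k$. For a), each machine broadcasts a constraint the first time it is selected, and all machines compute the same ellipsoids.

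For b), fix the list produced by the first $k$ passes and put $\widehat\sigma_i=\max_{l<k}\sigma_i(\widetilde E_l)$, with $\widehat\sigma_i=-\infty$ for $k=0$. This list is produced exactly when the listed constraints have the recorded levels and every unlisted constraint satisfies $\theta_i>\widehat\sigma_i+2\eta$. These are separate conditions on the individual levels. Given the list, the unlisted thresholds are therefore independent, and each has its original law conditioned on $\theta_i>\widehat\sigma_i+2\eta$. When an unlisted constraint is read, we compute $\widehat\sigma_i$, draw a fresh threshold from this conditional law and apply the test of Step 1. The threshold is recorded if the constraint is selected and forgotten otherwise. By induction on $k$, the lists have the same distribution as under A2. $\Box$
\vskip 5pt

By Markov's inequality, the bound on the list can be enforced by restarting whenever twice its value is exceeded. At most two runs are needed on average. For linear programs with at most $b$ nonzero coefficients per row, the state consists of $\widetilde O(bdL)$ numbers, to be compared with $\widetilde O(d^2)$ in \cite{liu}. We stress that Corollary \ref{stream} bounds the state, as is customary in information-theoretic accounts of streaming, and not the temporary workspace of Step 2.

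\subsection{Solving the subproblem}

The function $\Phi_{t,\cS}$ need not be convex in $(x,B)$. Its minimization nevertheless splits into two nested convex problems. For $\ell\in[-\log2,0]^{\cS}$ let
\be\label{inner}
V(\ell)=\min\{H_t(E):\ \sigma_0(E)\le1/4,\ \ \sigma_i(E)\le\exp(\ell_i),\ i\in\cS\}.
\ee
This is a convex problem in $(x,B)$, since each constraint asks that a fixed dilation of the ellipsoid about its center lie in a convex set. Choosing $\exp(\ell_i)=\max\{\sigma_i,1/2\}$ shows that
\be\label{outer}
\inf\Phi_{t,\cS}=\min_\ell\Big(V(\ell)+\frac12\sum_{i\in\cS}(\exp(\ell_i)-\theta_i)_+^2\Big).
\ee
The outer problem (\ref{outer}) is convex by the next Lemma, which is proved in the Appendix.

\begin{lem}\label{convex}
Under A1 the function $V$ is convex on $[-\log2,0]^{\cS}$ and is $d$-Lipschitz in the maximum norm.
\end{lem}

The feasible set of (\ref{inner}) is bounded and contains the ball of radius $1/16$ about $(0,I/4)$. Mixing a feasible point with $(0,I/4)$, with weight $\xi\le1/2$ on the latter, increases $H_t$ by at most $2\xi(t+d)$. So we may impose $B\succeq\xi I/4$ with $1/\xi$ polynomial in $t$, $d$ and the inverse accuracy, which makes $H_t$ Lipschitz. A Lipschitz convex function given by approximate values can be minimized by the ellipsoid method over a convex body, given by a membership test and known inner and outer balls, in time polynomial in the dimension and in the logarithms of the radii, the Lipschitz constant and the accuracy \cite[Section 4.3]{gls}. Applying this to (\ref{inner}) and then to (\ref{outer}), Step 2 takes a number of operations and containment tests that is polynomial in $d$, $|\cS_k|$, $L$ and $\log N$.

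For a halfspace the containment test is explicit. For a convex quadratic or second order cone constraint it reduces to maximizing a quadratic function over a ball, which is a trust region subproblem, together with a linear check. For general convex sets the test can be computationally hard. The bounds on rounds and constraints hold regardless.

\section{Appendix}

\noindent
{\bf Proof of Lemma \ref{kkt}.}
The function $\Phi_{t,\cN}$ is finite at $(0,I/2)$. On a sublevel set we have $\|x\|\le2$, $\|B\|\le1/2$ and a positive lower bound on $\det B$. The caps are closed conditions. They place the ellipsoid inside every $K_i$, so its center is interior and the scores are continuous there. Hence the sublevel sets are compact and a minimizer $E=(x,B)$ exists.

We use John's multiplier rule \cite{john}. Let $Y$ be a compact metric space, and let $F$ and $Q(\cdot,y)$, $y\in Y$, be continuously differentiable near a point $z$ of a Euclidean space, with $Q$ and its gradient jointly continuous. If $z$ is a local minimizer of $F$ subject to $Q(\cdot,y)\le0$ for all $y\in Y$, then a nontrivial nonnegative combination of $\nabla F(z)$ and the gradients of finitely many active constraints vanishes.

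Introduce the variables $x$, $M=B^2$ and $\tau_0,\ldots,\tau_N>0$. With $\tau_i=\sigma_i$, the point $(x,M,\tau)$ minimizes
$$
t\,c^Tx-\frac12\log\det M+\frac12\sum_{i\in\cN}(\tau_i-\theta_i)_+^2
$$
subject to the caps $\tau_0\le1/4$, $\tau_i\le1$ for $i\in\cN$, and
$$
\sqrt{a^TMa}-\tau_i(1-a^Tx)\le0,\qquad a\in K_i^\circ,\quad i=0,\ldots,N .
$$
Indeed, the last constraints say that the $i$-th score is at most $\tau_i$, and the penalties are nondecreasing. Their gradients are jointly continuous, also at $a=0$, where the constraint is inactive.

Along the direction $(0,-4M,-\tau)$ an active constraint indexed by $(i,a)$ has derivative $-2\|Ba\|+\|Ba\|<0$, and each cap has derivative $-\tau_i<0$. Thus the multiplier of the objective is positive, and we scale it to one. Let $\nu_j>0$ be the multipliers of the active constraints $(i_j,a_j)$ and $\pi_i\ge0$ those of the caps. Stationarity in $M$, $x$ and $\tau_i$ reads
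$$
M^{-1}=\sum_j\nu_j\frac{a_ja_j^T}{\|Ba_j\|},\qquad
tc+\sum_j\nu_js_ja_j=0,\qquad
e_i+\pi_i=\sum_{j:\,i_j=i}\nu_j(1-a_j^Tx).
$$
Set $\lambda_j=\nu_j\|Ba_j\|$. Multiplying the first equation by $B$ on both sides and the second by $B$ on the left gives (\ref{john}). Since $1-a_j^Tx=\|Ba_j\|/s_j$, the third equation is $w_i=e_i+\pi_i$. As $\pi_i$ vanishes unless its cap is active, $w_i\in\partial\psi_i(\sigma_i)$. $\Box$

\vskip 5pt\noindent
{\bf Proof of Lemma \ref{convex}.}
The preceding proof applies to (\ref{inner}), with $\cS$ in place of $\cN$, caps $\exp(\ell_i)$ and no quadratic penalty. It gives a minimizer $E$ satisfying (\ref{john}), for which every $\sigma_{i_j}$ equals its cap. Let $E'$ be a minimizer for another vector $\ell'$. The derivation of (\ref{qbound}) and (\ref{identity}) uses only (\ref{john}) and the fact that each $a_j$ attains its score, so both remain valid. Hence $\log q_j\le\ell'_{i_j}-\ell_{i_j}$ if $i_j\ne0$, and $\log q_j\le0$ if $i_j=0$. Dropping the nonnegative terms in (\ref{identity}) we get
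$$
V(\ell')\ge V(\ell)-\sum_{j:\,i_j\ne0}\lambda_j(\ell'_{i_j}-\ell_{i_j}).
$$
So $V$ has a subgradient at every point, and its $1$-norm is at most $\sum_j\lambda_j=d$. Both claims follow. $\Box$

\end{document}
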